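\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title{On the hardness of recognizing visibility graphs of simple polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The visibility graph of a simple polygon records which pairs of its vertices see each other. Whether these graphs can be recognized in polynomial time has been asked since the 1980s. The problem lies in PSPACE, efficient algorithms exist for a few special shapes, and to our knowledge no hardness result was known.

We prove that: (1) recognizing visibility graphs of simple polygons is NP-hard, and so is recognizing their induced subgraphs and their pseudo-linear generalizations; (2) unless P${}={}$NP, one cannot find a boundary cycle in polynomial time, even when the input is promised to be a visibility graph. Under the ETH, none of these tasks can be done in time $2^{o(n)}$. We adapt the reduction from quartet consistency that Dupr\'e la Tour, Lafond and Ndiaye devised for mim-width. In our polygons, each quartet is checked by two pinhole cameras, one behind the other.
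\end{abstract}

\section{Introduction}

Two vertices of a simple polygon \emph{see} each other if the segment between them stays in the polygon. The resulting \emph{visibility graph} is a basic object of computational geometry, used for shortest paths and for guarding problems~\cite{OR87}. It is easy to compute from the polygon. The inverse question is the \emph{visibility graph recognition problem}: given a graph, is it the visibility graph of some simple polygon? This is one of the oldest open problems of the area; see the book of O'Rourke~\cite{OR87} and the survey of Ghosh and Goswami~\cite{GG13}. The survey also asks how to find, in a given visibility graph, the Hamiltonian cycle that forms the boundary.

Everett~\cite{Eve90} placed recognition in PSPACE. Polynomial algorithms are known for special shapes such as spirals~\cite{EC90} and towers~\cite{CLS97}. Ghosh~\cite{Gho97} gave necessary conditions on a graph together with its boundary cycle. O'Rourke and Streinu~\cite{OS97} replaced lines by pseudolines and showed that recognizing visibility graphs of \emph{pseudo-polygons} is in NP. This class is strictly larger~\cite{Str05}, and it was characterized by Gibson, Krohn and Wang~\cite{GKW15}. Davies, Krawczyk, McCarty and Walczak~\cite{DKMW23} studied two hereditary extensions, the \emph{curve visibility} and \emph{curve pseudo-visibility} graphs.

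The closest lower bounds that we know concern settings with obstacles in the interior. Recognition is NP-hard~\cite{Roy16}, and in fact $\exists\mathbb R$-complete~\cite{CH17}, for visibility graphs of point sets. It is also $\exists\mathbb R$-complete for polygons with holes~\cite{BOZ18}. We show that no holes are needed for NP-hardness.

\begin{restatable}{theorem}{thmrec}\label{thm:rec}
It is NP-hard to decide whether a graph is the visibility graph of a simple polygon. Under the ETH, no algorithm does so in time $2^{o(n)}$ on $n$-vertex graphs. Both statements also hold for induced subgraphs of such graphs, for curve visibility graphs, for curve pseudo-visibility graphs, and for visibility graphs of pseudo-polygons. For the last class, recognition is NP-complete.
\end{restatable}

\begin{restatable}{theorem}{thmbd}\label{thm:bd}
Consider the following task: given a graph $G$ that is promised to be the visibility graph of a simple polygon, list $V(G)$ in the boundary order of some simple polygon with visibility graph $G$. This cannot be done in polynomial time unless P${}={}$NP, and it cannot be done in time $2^{o(n)}$ under the ETH.
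\end{restatable}

Here ETH stands for the Exponential Time Hypothesis~\cite{IP01}.

The plan of the proof is taken from Dupr\'e la Tour, Lafond and Ndiaye~\cite{DLN26}, who showed that graphs of small mim-width and sim-width are hard to recognize. They reduce from Unrooted Quartet Consistency (\textsc{UQC}). Each quartet receives a gadget in which induced matchings of size two force the right topology. Different gadgets are completely joined, so that the graph does not depend on the unknown solution. Positive instances are laid out along a caterpillar and negative ones fail the weakest width condition, so one reduction covers all the parameters in between.

The link with polygons appears in the complement. An induced matching of size two in $\overline G$ is a chordless $4$-cycle in $G$. In a visibility graph, the two non-edges of such a cycle cannot alternate along the boundary, which is a quartet constraint on the boundary order. Joining the gadgets completely in $\overline G$ means that they do not see each other. What has to be added is a gadget that a polygon can realize for \emph{every} order satisfying its quartet, always with the same visibility graph. Ours consists of two small convex chambers behind narrow windows. Narrow pockets aimed at chosen vertices are a familiar device in hardness proofs about polygons~\cite{LL86,LS95}; we use them to copy a cyclic order.

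Our input is a graph alone. Much of the literature studies the variant in which the boundary cycle is also prescribed, and our results do not determine the complexity of that variant. We also do not know whether recognition belongs to NP.

\section{Preliminaries}

\subsection{Notations and Definitions}

Graphs are finite and simple. A \emph{simple polygon} $\Pi$ is the closed region bounded by a simple closed polygonal curve. It is in \emph{general position} if no three vertices are collinear. Vertices $u,v$ are adjacent in the visibility graph if the segment $uv$ is contained in $\Pi$. Some authors use \emph{strict} visibility, where $uv$ must be a side of $\Pi$ or have its relative interior in the interior of $\Pi$. The two conventions agree in general position, and our proofs work for both.

We view a \emph{cyclic order} of $V(G)$ as a placement of the vertices at distinct points of the oriented circle $\mathbb R/\mathbb Z$. A triple $(a,b,c)$ is \emph{positive} if, starting from $a$, we meet $b$ before $c$. Otherwise it is \emph{negative}. An \emph{ordered $4$-hole} consists of four vertices $a,b,c,d$, in this cyclic order, such that $ab,bc,cd,da$ are edges and $ac,bd$ are not. A cyclic order is \emph{admissible} if it has no ordered $4$-hole. Let $\mathcal A$ be the class of graphs that have an admissible order. It is closed under taking induced subgraphs.

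The next lemma is the smallest case of Ghosh's first necessary condition~\cite{Gho97}. We give a proof that allows collinear vertices.

\begin{lemma}\label{lem:ghosh}
The boundary order of a simple polygon is an admissible order of its visibility graph.
\end{lemma}

\begin{proof}
Let $a,b,c,d$ be vertices of $\Pi$ in this cyclic order, and suppose that the pairs $ab,bc,cd,da$ are visible. We show that $ac$ or $bd$ is visible.

Suppose that one of the four vertices lies on one of the four segments without being an end of it. Under strict visibility this is impossible. Under ordinary visibility that segment contains $ac$ or $bd$, and we are done. We may therefore assume that consecutive segments share only their common end, and that opposite segments are disjoint or cross transversally.

The pairs $\{a,b\}$ and $\{c,d\}$ do not alternate on the boundary, so they can be joined by two disjoint arcs that run outside $\Pi$. If $ab$ crossed $cd$, adding these arcs would give two simple closed curves that cross exactly once, which is impossible. The same applies to $bc$ and $da$. Thus $abcd$ is a simple quadrilateral whose boundary lies in $\Pi$. As the complement of $\Pi$ is connected and unbounded, the interior of the quadrilateral lies in the interior of $\Pi$. Every simple quadrilateral has an internal diagonal, and this diagonal is visible under both conventions.
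\end{proof}

\paragraph{Variants.}
A \emph{curve visibility graph} has as vertices finitely many points of a Jordan curve, two being adjacent when the segment between them avoids the exterior of the curve. Replacing the lines through pairs of vertices by an arrangement of pseudolines gives \emph{curve pseudo-visibility graphs}. Doing the same for polygons gives the visibility graphs of \emph{pseudo-polygons}. We need only the following facts about these classes.

\begin{theorem}[\cite{DKMW23,OS97}]\label{thm:variants}
Each of these three classes contains the visibility graphs of simple polygons in general position, and is contained in the class of curve pseudo-visibility graphs. A curve pseudo-visibility graph, ordered along its curve, has no ordered $4$-hole. Recognizing visibility graphs of pseudo-polygons is in NP.
\end{theorem}

\subsection{Unrooted Quartet Consistency}

A \emph{quartet} $[ab|cd]$ on a set $P$ of points consists of two disjoint unordered pairs $\{a,b\}$ and $\{c,d\}$ of points. Given $P$ and a set $Q$ of quartets, \textsc{UQC} asks for a tree with leaf set $P$ in which the two pairs of each quartet are separated by an edge. Steel~\cite{Ste92} proved that this is NP-hard. As stressed in~\cite{DLN26}, his positive instances are satisfied by caterpillars, that is, by linear orders.

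We only need this linear case. A linear order of $P$ \emph{satisfies} $[ab|cd]$ if $a$ and $b$ both precede $c$ and $d$, or both follow them. It satisfies $Q$ if it satisfies every quartet of $Q$.

\begin{theorem}[\cite{Ste92,DLN26}]\label{thm:uqc}
It is NP-hard to decide whether some linear order of $P$ satisfies $Q$. Under the ETH, this cannot be done in time $2^{o(|P|+|Q|)}$.
\end{theorem}

\begin{proof}
For completeness, here is a short derivation. In \textsc{Betweenness} we are given triples $(a,b,c)$ over a ground set, and we seek a linear order that puts $b$ between $a$ and $c$ for every triple. This problem is NP-hard~\cite{Opa79}. Under the ETH it has no algorithm that is subexponential in the number of elements plus triples; see the proof of the ETH bound for \textsc{UQC} in~\cite{DLN26}.

For each triple $(a,b,c)$, add two new points $e,f$ and the quartets $[ae|bf]$ and $[eb|fc]$. In an order satisfying both, $a<b$ is equivalent to $e<f$, which is equivalent to $b<c$. So $b$ lies between $a$ and $c$. Conversely, given a solution of \textsc{Betweenness}, insert $e$ next to $b$ on the side of $a$, and $f$ next to $b$ on the side of $c$. Both quartets are then satisfied. The new instance has linear size.
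\end{proof}

\section{Visibility graphs and their variants}

Let $(Q,P)$ be an instance with $N=|P|\ge4$. We build a graph $G$ as follows (see Figure~\ref{fig:gadget}).

\begin{itemize}
\item \textbf{Vertices:} We take the points of $P$ and one reference vertex $\omega$. For each quartet $q=[ab|cd]$ we add twelve vertices:
\[
g_q,\ g'_q,\ h_q,\ h'_q,\qquad
u^q_\omega,\ u^q_a,\ u^q_b,\ u^q_c,\ u^q_d,\qquad
x^q_\omega,\ x^q_{ab},\ x^q_{cd}.
\]
\item \textbf{Edges:} The set
\[
K=P\cup\{\omega\}\cup\{g_q,g'_q : q\in Q\}
\]
is a clique. For each $q=[ab|cd]$, so are
\[
U_q=\{g_q,g'_q,h_q,h'_q,u^q_\omega,u^q_a,u^q_b,u^q_c,u^q_d\}
\quad\text{and}\quad
X_q=\{h_q,h'_q,x^q_\omega,x^q_{ab},x^q_{cd}\}.
\]
The only other edges are $vu^q_v$ for $v\in\{\omega,a,b,c,d\}$, and
\[
x^q_\omega u^q_\omega,\qquad x^q_{ab}u^q_a,\quad x^q_{ab}u^q_b,\qquad x^q_{cd}u^q_c,\quad x^q_{cd}u^q_d .
\]
\end{itemize}

\begin{figure}[ht]
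\centering
\begin{tikzpicture}[scale=0.95,
 v/.style={circle,draw,fill=white,minimum size=0.8cm,inner sep=0pt,font=\small}]
\draw[rounded corners,dashed] (-0.9,2.95) rectangle (9.2,5.5);
\draw[rounded corners,dotted,thick] (-0.7,0.65) rectangle (9.0,4.05);
\draw[rounded corners,dashed] (-0.9,-0.8) rectangle (9.2,1.75);
\node at (-1.35,4.7) {$K$};
\node at (-1.35,2.35) {$U_q$};
\node at (-1.35,0) {$X_q$};
\node[v] (w) at (0,4.7) {$\omega$};
\node[v] (a) at (1.6,4.7) {$a$};
\node[v] (b) at (2.8,4.7) {$b$};
\node[v] (c) at (4.4,4.7) {$c$};
\node[v] (d) at (5.6,4.7) {$d$};
\node at (7.7,4.7) {$\cdots$};
\node[v] at (7.1,3.5) {$g_q$};
\node[v] at (8.3,3.5) {$g'_q$};
\node[v] (uw) at (0,2.35) {$u^q_\omega$};
\node[v] (ua) at (1.6,2.35) {$u^q_a$};
\node[v] (ub) at (2.8,2.35) {$u^q_b$};
\node[v] (uc) at (4.4,2.35) {$u^q_c$};
\node[v] (ud) at (5.6,2.35) {$u^q_d$};
\node[v] at (7.1,1.2) {$h_q$};
\node[v] at (8.3,1.2) {$h'_q$};
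\node[v] (xw) at (0,0) {$x^q_\omega$};
\node[v] (xab) at (2.2,0) {$x^q_{ab}$};
\node[v] (xcd) at (5,0) {$x^q_{cd}$};
\draw (w)--(uw)--(xw);
\draw (a)--(ua)--(xab)--(ub)--(b);
\draw (c)--(uc)--(xcd)--(ud)--(d);
\end{tikzpicture}
\caption{The gadget of $q=[ab|cd]$. Each box is a clique, whose edges are not drawn.}
\label{fig:gadget}
\end{figure}

We have $|V(G)|=|P|+12|Q|+1$. In the polygon, $K$ will be a convex room, $U_q$ a chamber behind the window $g_qg'_q$, and $X_q$ a second chamber behind the window $h_qh'_q$. Both theorems will follow from the next statement.

\begin{proposition}\label{prop:main}
If some linear order of $P$ satisfies $Q$, then $G$ is the visibility graph of a simple polygon in general position. Otherwise, $G$ has no admissible cyclic order.
\end{proposition}

We prove the second assertion first. A \emph{prism} is a graph made of two disjoint triangles $y_1y_2y_3$ and $z_1z_2z_3$ and the three edges $y_iz_i$. The following lemma is essentially the classical observation that in a proper family of circular arcs, the starting points and the ending points come in the same cyclic order.

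\begin{lemma}\label{lem:prism}
Suppose that $y_1,y_2,y_3,z_1,z_2,z_3$ induce a prism, labelled as above. In every admissible order, the triples $(y_1,y_2,y_3)$ and $(z_1,z_2,z_3)$ have the same sign.
\end{lemma}

\begin{proof}
After exchanging the indices $2$ and $3$ if necessary, $(y_1,y_2,y_3)$ is positive. Put $y_4=y_1$ and $z_4=z_1$. Lift the $y_i$ to real numbers $Y_1<Y_2<Y_3<Y_4=Y_1+1$, and let $Z_i$ be the lift of $z_i$ in the interval $(Y_i,Y_i+1)$. Then $Z_4=Z_1+1$.

If $Z_{i+1}<Z_i$ for some $i\le3$, then
\[
Y_i<Y_{i+1}<Z_{i+1}<Z_i<Y_i+1,
\]
so $y_i,y_{i+1},z_{i+1},z_i$ is an ordered $4$-hole. Hence $Z_1<Z_2<Z_3<Z_1+1$, and $(z_1,z_2,z_3)$ is positive.
\end{proof}

\begin{lemma}\label{lem:sound}
Take an admissible cyclic order of $G$, and list the points of $P$ as they are met starting from $\omega$. This linear order satisfies $Q$.
\end{lemma}

\begin{proof}
Let $q=[ab|cd]\in Q$, let $v\in\{a,b\}$ and let $w\in\{c,d\}$. The triangles $(\omega,v,w)$ and $(u^q_\omega,u^q_v,u^q_w)$ induce a prism, with vertices matched in the order written. So do the triangles $(u^q_\omega,u^q_v,u^q_w)$ and $(x^q_\omega,x^q_{ab},x^q_{cd})$. By Lemma~\ref{lem:prism}, the sign of $(\omega,v,w)$ equals the sign of $(x^q_\omega,x^q_{ab},x^q_{cd})$, which does not depend on $v$ and $w$. If this sign is positive, then $a$ and $b$ both precede $c$ and $d$. If it is negative, they both follow them.
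\end{proof}

We now turn to the construction of the polygon. Write $\gamma(t)=(t,t^2)$. The line through $\gamma(s)$ and $\gamma(t)$, for $s<t$, has slope $s+t$. The point $\gamma(r)$ is strictly below this line if $s<r<t$, and strictly above it if $r<s$ or $r>t$. Any three or more points of the parabola are the vertices of a strictly convex polygon, in which points with consecutive parameters span a side.

If $W$ is a segment and $p$ is a point not on its line, the \emph{view of $p$ through $W$} is the union of the rays from $p$ that meet $W$. The next lemma provides a camera: it puts a small copy of the parabola behind a window, so that each point of the copy sees a prescribed arc of the original.

\begin{lemma}\label{lem:camera}
Let $m\in\mathbb R$ and $0<\delta<\lambda$. Put $m'=m+\delta$, and let $W$ be the segment $\gamma(m)\gamma(m')$. There is an invertible affine map $A=A_{m,\delta,\lambda}$ of the plane with the following properties.
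\begin{enumerate}
\item[(i)] $A$ sends $\gamma(m)$ to $\gamma(m)$, and $\gamma(m'-\lambda)$ to $\gamma(m')$. It sends the open half-plane above the line $\gamma(m'-\lambda)\gamma(m)$ onto the open half-plane below the line of $W$.
\item[(ii)] If $z>m'$ and $z<t<z+\lambda$, then the segment from $A(\gamma(z))$ to $\gamma(t)$ crosses $W$ at an interior point of $W$.
\item[(iii)] If $z>m'$ and the interval $[t,t']$, with $t\le t'$, is disjoint from $[m,m']\cup[z,z+\lambda]$, then the segment $\gamma(t)\gamma(t')$ is disjoint from the view of $A(\gamma(z))$ through $W$.
\item[(iv)] For fixed $m$ and $\lambda$, as $\delta\to0$ the map $A$ tends to the constant $\gamma(m)$, uniformly on bounded sets.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varepsilon=\delta/(\lambda-\delta)$, and define affine functions $L$ and $\ell$ by
\[
x^2-L(x)=(x-m)(x-m'),\qquad x^2-\ell(x)=(x-m)(x-m'+\lambda).
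\]
Their graphs are the line of $W$ and the line $\gamma(m'-\lambda)\gamma(m)$, respectively. Set
\[
A(x,y)=\bigl(x^*,\ L(x^*)-\varepsilon\,(y-\ell(x))\bigr),
\qquad\text{where } x^*=m-\varepsilon(x-m).
\]
This map is affine and invertible. Since $\varepsilon(\lambda-\delta)=\delta$, we have
\begin{equation}\label{eq:star}
m-x^*=\varepsilon(x-m),\qquad m'-x^*=\varepsilon(x-m'+\lambda).
\end{equation}
Property (i) follows. Property (iv) holds because $\varepsilon\to0$, the coefficients of $L$ and $\ell$ stay bounded, and $L(m)=m^2$.

Now let $z>m'$ and $p=A(\gamma(z))$. The point $p$ has abscissa $z^*<m$, and lies below the graph of $L$ at vertical distance $\varepsilon(z-m)(z-m'+\lambda)$. The slope of $L$ is $m+m'$. By~\eqref{eq:star}, the line $L_1$ through $p$ and $\gamma(m)$, and the line $L_2$ through $p$ and $\gamma(m')$, have slopes
\[
(m+m')+(z-m'+\lambda)=m+(z+\lambda)
\quad\text{and}\quad
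(m+m')+(z-m)=m'+z.
\]
So $L_1$ is the line $\gamma(m)\gamma(z+\lambda)$, and $L_2$ is the line $\gamma(m')\gamma(z)$. As $L_1$ has the larger slope and $p$ lies to the left of $W$, the view of $p$ is the set of points on or below $L_1$ and on or above $L_2$.

If $z<t<z+\lambda$, then $\gamma(t)$ is strictly below $L_1$, strictly above $L_2$, and strictly above the line of $W$. This gives (ii). In (iii), the interval $[t,t']$ lies to the left of $m$, or to the right of $z+\lambda$, or strictly between $m'$ and $z$. In the first two cases both ends of the segment are strictly above $L_1$. In the third case both are strictly below $L_2$.
\end{proof}

\begin{lemma}\label{lem:complete}
If some linear order of $P$ satisfies $Q$, then $G$ is the visibility graph of a simple polygon in general position.
\end{lemma}

\begin{proof}
Let $r(v)\in\{1,\dots,N\}$ be the rank of $v\in P$ in such an order, and put $r(\omega)=-2N$. Give the quartets distinct integer labels $\mu_q<-5N$. For each $q=[ab|cd]$, name the pairs so that $a,b$ precede $c,d$; the gadget is symmetric in the two pairs, so this does not change $G$. Put $s_q=\max\{r(a),r(b)\}$. Let $\delta\in(0,1/4)$ be small, as specified below.

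\medskip\noindent\emph{The pieces.}
Define convex polygons $R$, $C^\circ_q$ and $D^\circ_q$, whose vertices are labelled by $K$, $U_q$ and $X_q$ respectively. Each vertex is placed at $\gamma(t)$, with $t$ given by the table. The last column is used later.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|l|l|l}
\text{polygon}&\text{vertex}&\text{parameter }t&\text{interval}\\ \hline
R&g_q,\ g'_q&\mu_q,\ \ \mu_q+\delta&\\
 &v\in P\cup\{\omega\}&r(v)&\\ \hline
C^\circ_q&g'_q,\ g_q&\mu_q+\delta-\frac12,\ \ \mu_q&\\
 &h_q&-4N&[-4N,\,-4N+\frac12]\\
 &h'_q&-4N+\delta&[-4N+\delta,\,-4N+\delta+\frac12]\\
 &u^q_v&r(v)-\frac14&[r(v)-\frac14,\,r(v)+\frac14]\\ \hline
D^\circ_q&h'_q,\ h_q&-5N+\delta,\ \ -4N&\\
 &x^q_\omega&-3N&[-3N,\,-2N]\\
 &x^q_{ab}&s_q-N&[s_q-N,\,s_q]\\
 &x^q_{cd}&s_q&[s_q,\,s_q+N]
\end{array}
\]
The pair $g_q,g'_q$ spans a side of both $R$ and $C^\circ_q$. The pair $h_q,h'_q$ spans a side of both $C^\circ_q$ and $D^\circ_q$. Using Lemma~\ref{lem:camera}, let
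\[
A_q=A_{\mu_q,\delta,1/2},\qquad B=A_{-4N,\delta,N},\qquad
C_q=A_q(C^\circ_q),\qquad D_q=A_q(B(D^\circ_q)).
\]
Let $\Pi$ be the union of $R$ and of all the $C_q$ and $D_q$. We call these convex polygons the \emph{pieces}.

\medskip\noindent\emph{The union is a simple polygon.}
By Lemma~\ref{lem:camera}(i), $C_q$ and $R$ lie on opposite sides of the line $g_qg'_q$ and meet exactly in their common side $g_qg'_q$, with matching labels. Likewise $B(D^\circ_q)$ meets $C^\circ_q$ exactly in the side $h_qh'_q$, so the same is true of $D_q$ and $C_q$. We call these common sides \emph{windows}.

Let $\delta\to0$. By (iv), $B(D^\circ_q)$ shrinks to $\gamma(-4N)$. The line through the side $g'_qg_q$ of $C^\circ_q$ tends to the line $\gamma(\mu_q-\frac12)\gamma(\mu_q)$, which passes strictly below $\gamma(-4N)$. So for small $\delta$, the polygon $B(D^\circ_q)$ is strictly above the former line, and by (i) the piece $D_q$ is disjoint from $R$. By (iv) again, $C_q\cup D_q$ shrinks to $\gamma(\mu_q)$. Hence, for small $\delta$, these sets are disjoint for distinct quartets.

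Fix such a $\delta$. The pieces are glued along the windows in the pattern of a tree and have no other intersections. Thus $\Pi$ is a simple polygon with vertex set $V(G)$, possibly with some angles equal to $\pi$.

\medskip\noindent\emph{The visibility graph is $G$.}
Two vertices of a common piece see each other by convexity. This gives the cliques $K$, $U_q$ and $X_q$. For the other pairs, note that a segment contained in $\Pi$ must meet every window that separates its ends. If a segment starts at $p$ and meets a window $W$, it lies in the view of $p$ through $W$.

First let $p$ be one of $x^q_\omega,x^q_{ab},x^q_{cd}$. Undo the affine map $A_q$ and apply Lemma~\ref{lem:camera} to $B$. The interval $[z,z+\lambda]$ of $p$ is the one in the table. Among the parameters of $C^\circ_q$, the three intervals contain exactly those of
\[
u^q_\omega,\qquad u^q_a\text{ and }u^q_b,\qquad u^q_c\text{ and }u^q_d,
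\]
respectively, and they contain them in their interiors. Here we use that $r(a),r(b)\le s_q<r(c),r(d)$. By (ii), $p$ sees the listed vertices. By (iii), it sees no other vertex of $U_q\setminus X_q$. Also by (iii), applied to $[\mu_q+\delta-\frac12,\mu_q]$, its view misses the window $g_qg'_q$. So $p$ sees nothing outside $U_q\cup X_q$.

Next let $p\in U_q\setminus\{g_q,g'_q\}$, and apply Lemma~\ref{lem:camera} to $A_q$. The interval of $u^q_v$ contains $r(v)$ in its interior and contains no other parameter of $R$. The intervals of $h_q$ and $h'_q$ contain no parameter of $R$. For $q'\ne q$, the interval $[\mu_{q'},\mu_{q'}+\delta]$ is disjoint from all these intervals and from $[\mu_q,\mu_q+\delta]$. So the view of $p$ misses the window $g_{q'}g'_{q'}$. It follows that, outside $U_q\cup X_q$, the vertex $u^q_v$ sees exactly $v$, while $h_q$ and $h'_q$ see nothing.

Every pair of vertices not in a common piece falls under one of these two cases. Therefore the visibility graph of $\Pi$ is $G$.

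\medskip\noindent\emph{General position.}
The pieces are strictly convex, and the crossings given by (ii) are interior to the windows. So each visible pair spans either a side of $\Pi$ or a segment whose relative interior lies in the interior of $\Pi$. Each invisible pair spans a segment that contains a point outside the closed set $\Pi$. These properties, and the simplicity of $\Pi$, survive any sufficiently small perturbation of the vertices. We may thus put $\Pi$ in general position without changing its visibility graph.
\end{proof}

Lemmas~\ref{lem:sound} and~\ref{lem:complete} together give Proposition~\ref{prop:main}.

\thmrec*

\begin{proof}
Let $\mathcal C$ be any subclass of $\mathcal A$ that contains the visibility graphs of all simple polygons in general position. By Proposition~\ref{prop:main}, we have $G\in\mathcal C$ if and only if some linear order of $P$ satisfies $Q$. The graph $G$ is computed in polynomial time and has $|P|+12|Q|+1$ vertices. By Theorem~\ref{thm:uqc}, recognizing $\mathcal C$ is NP-hard, and under the ETH it cannot be done in time $2^{o(n)}$.

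By Lemma~\ref{lem:ghosh}, we may take for $\mathcal C$ the visibility graphs of simple polygons, under either convention and with or without general position. Since $\mathcal A$ is closed under induced subgraphs, we may also take the induced subgraphs of these graphs. Theorem~\ref{thm:variants} covers the other three classes, and gives membership in NP for pseudo-polygons.
\end{proof}

\paragraph{Remarks on the hard instances.}
Every visibility graph is Hamiltonian, so one might suspect that the hardness comes from Hamiltonicity. It does not. Whether or not $Q$ is satisfiable, the path
\[
g_q,\ h_q,\ x^q_\omega,\ x^q_{ab},\ x^q_{cd},\ h'_q,\ u^q_\omega,\ u^q_a,\ u^q_b,\ u^q_c,\ u^q_d,\ g'_q
\]
covers the gadget of $q$, and these paths extend through the clique $K$ to a Hamiltonian cycle of $G$. Nor does the hardness come from the difficulty of straightening pseudolines. Our negative instances already violate Ghosh's first condition on four vertices, in every cyclic order. In particular, recognizing $\mathcal A$ is NP-complete.

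\paragraph{What if the boundary is prescribed?}
The reduction hides the solution of the quartet instance in the boundary order. Once that order is given, Lemma~\ref{lem:sound} reads the solution off. A hardness proof for the prescribed version would have to hide its choices elsewhere, for instance in the coordinates or in the choice of the vertex that blocks an invisible pair. We have not found such a reduction.

\section{Boundary cycles}

Hardness of recognition does not by itself exclude an algorithm that finds the boundary whenever one exists, because we might be unable to check its output. For our graphs, Lemma~\ref{lem:sound} supplies the check.

\thmbd*

\begin{proof}
Suppose that an algorithm performs the task within $T(n)$ steps on all $n$-vertex visibility graphs. Given $(Q,P)$, build $G$ and run the algorithm for at most $T(|V(G)|)$ steps. If it returns a cyclic order of $V(G)$, list the points of $P$ starting from $\omega$, and accept if this linear order satisfies $Q$. Reject in all other cases.

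We never accept an unsatisfiable instance. If $Q$ is satisfiable by a linear order, then $G$ is a visibility graph by Lemma~\ref{lem:complete}. The algorithm therefore returns the boundary order of some polygon with visibility graph $G$. This order is admissible by Lemma~\ref{lem:ghosh}, so we accept by Lemma~\ref{lem:sound}.

If $T$ is a polynomial, Theorem~\ref{thm:uqc} gives P${}={}$NP. If the running time is $2^{o(n)}$, then for each $\eta>0$ we may take $T(n)=c_\eta2^{\eta n}$ with a suitable constant $c_\eta$. As $|V(G)|$ is linear in $|P|+|Q|$, this contradicts the ETH.
\end{proof}

The same bounds therefore apply to the \emph{reconstruction problem}, in which one must output a polygon, with its vertices labelled by $V(G)$, whose visibility graph is $G$.

\section{Open problems}

The main remaining question is the complexity of recognition when the boundary cycle is part of the input. Is it polynomial, NP-hard, or $\exists\mathbb R$-complete?

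When the boundary is not given, the problem is now known to be NP-hard and to lie in PSPACE. Is it in NP, as it is for pseudo-polygons?

Finally, our construction relies on chambers that are hidden behind narrow windows. Does recognition remain NP-hard for star-shaped polygons, for monotone polygons, or for terrains?

\begin{thebibliography}{DKMW23}

\bibitem[BOZ18]{BOZ18}
H. Boomari, M. Ostovari and A. Zarei.
Recognizing visibility graphs of polygons with holes and internal-external visibility graphs of polygons.
arXiv preprint, 2018.

\bibitem[CH17]{CH17}
J. Cardinal and U. Hoffmann.
Recognition and complexity of point visibility graphs.
\emph{Discrete Comput. Geom.} 57, 2017.

\bibitem[CLS97]{CLS97}
P. Colley, A. Lubiw and J. Spinrad.
Visibility graphs of towers.
\emph{Comput. Geom.} 7, 1997.

\bibitem[DKMW23]{DKMW23}
J. Davies, T. Krawczyk, R. McCarty and B. Walczak.
Colouring polygon visibility graphs and their generalizations.
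\emph{J. Combin. Theory Ser. B} 161, 2023.

\bibitem[DLN26]{DLN26}
M. Dupr\'e la Tour, M. Lafond and N. Ndiaye.
On the hardness of recognizing graphs of small mim-width and its variants.
\emph{ICALP 2026}, LIPIcs 374. Preprint on arXiv, December 2025.

\bibitem[EC90]{EC90}
H. Everett and D. G. Corneil.
Recognizing visibility graphs of spiral polygons.
\emph{J. Algorithms} 11, 1990.

\bibitem[Eve90]{Eve90}
H. Everett.
\emph{Visibility Graph Recognition}.
PhD thesis, University of Toronto, 1990.

\bibitem[GG13]{GG13}
S. K. Ghosh and P. P. Goswami.
Unsolved problems in visibility graphs of points, segments, and polygons.
\emph{ACM Comput. Surv.} 46, 2013.

\bibitem[Gho97]{Gho97}
S. K. Ghosh.
On recognizing and characterizing visibility graphs of simple polygons.
\emph{Discrete Comput. Geom.} 17, 1997.

\bibitem[GKW15]{GKW15}
M. Gibson, E. Krohn and Q. Wang.
A characterization of visibility graphs for pseudo-polygons.
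\emph{ESA 2015}.

\bibitem[IP01]{IP01}
R. Impagliazzo and R. Paturi.
On the complexity of $k$-SAT.
\emph{J. Comput. Syst. Sci.} 62, 2001.

\bibitem[LL86]{LL86}
D. T. Lee and A. K. Lin.
Computational complexity of art gallery problems.
\emph{IEEE Trans. Inform. Theory} 32, 1986.

\bibitem[LS95]{LS95}
Y.-L. Lin and S. S. Skiena.
Complexity aspects of visibility graphs.
\emph{Int. J. Comput. Geom. Appl.} 5, 1995.

\bibitem[Opa79]{Opa79}
J. Opatrn\'y.
Total ordering problem.
\emph{SIAM J. Comput.} 8, 1979.

\bibitem[O'R87]{OR87}
J. O'Rourke.
\emph{Art Gallery Theorems and Algorithms}.
Oxford University Press, 1987.

\bibitem[OS97]{OS97}
J. O'Rourke and I. Streinu.
Vertex-edge pseudo-visibility graphs: characterization and recognition.
\emph{SoCG 1997}.

\bibitem[Roy16]{Roy16}
B. Roy.
Point visibility graph recognition is NP-hard.
\emph{Int. J. Comput. Geom. Appl.} 26, 2016.

\bibitem[Ste92]{Ste92}
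M. Steel.
The complexity of reconstructing trees from qualitative characters and subtrees.
\emph{J. Classification} 9, 1992.

\bibitem[Str05]{Str05}
I. Streinu.
Non-stretchable pseudo-visibility graphs.
\emph{Comput. Geom.} 31, 2005.

\end{thebibliography}

\end{document}
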